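\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{{\bf R}}
\newcommand{\EE}{{\bf E}}
\newcommand{\bH}{{\bf H}}
\newcommand{\e}{{\mathrm{e}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\Ent}{{\mathrm{Ent}}}
\newcommand{\Var}{{\mathrm{Var}}}
\newcommand{\sd}{{\mathrm{sd}}}
\newcommand{\dv}{{\mathrm{div}}}
\newcommand{\dist}{{\mathrm{dist}}}
\newcommand{\eqr}[1]{(\ref{#1})}

\title{The log Sobolev deficit and mixtures of gaussians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the deficit in the log Sobolev inequality, in every dimension, up to a factor of $5/2$: It is the least cost of writing the measure as a mixture of approximate gaussians. We answer a question of Eldan, Lehec and Shenfeld on dimension-free stability, and prove the corresponding structure theorem for the sharp log Sobolev inequality on submanifolds, with a constant independent of dimension and codimension. On a shrinker, the deficit is the logarithm of the entropy. This extends Poincar\'e's observation that high-dimensional spheres are gaussian to all shrinkers, and all minimal submanifolds of spheres, of bounded entropy.
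\end{abstract}

\maketitle

\section{Introduction}

The gaussian is singled out in two classical ways. It is the only case of equality in the log Sobolev inequality, \cite{St, Gr, Ca}, and it is what a round sphere looks like in high dimensions, \cite{Po}. Colding and Minicozzi, \cite{CM3}, brought the two together. They introduced an elliptic and a parabolic deficit function, showed that the first converges to the second as the dimension grows, and deduced the log Sobolev inequality. Up to a constant, the integral of their parabolic deficit function is Perelman's $\cW$ functional, \cite{P}. Its excess over the gaussian value is the \emph{log Sobolev deficit}.

Once the deficit is known to be nonnegative, the basic question is what it measures. Since the inequality does not see the dimension, neither should the answer. There is a large literature on this. Fathi, Indrei and Ledoux, \cite{FIL}, showed that the deficit controls the distance to a gaussian for measures that satisfy a Poincar\'e inequality. Dolbeault, Esteban, Figalli, Frank and Loss, \cite{DEFFL}, proved a dimension-free $L^2$ estimate with no such assumption. The $L^2$ distance is bounded, so this is an estimate for small deficits. In stronger distances, such as relative entropy or the Wasserstein distance $W_2$, a measure with tiny deficit can be far from every gaussian, \cite{K, ELS}.

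The counterexamples are mixtures of gaussians, and Eldan, Lehec and Shenfeld, \cite{ELS}, proposed that mixtures are the only obstruction. They proved that every measure $\mu$ on $\RR^n$ with deficit $\delta$ satisfies $W_2^3 \leq 15 \, \sqrt{n} \, \delta$ for some mixture, and they asked for the following dimension-free statement. Here $\gamma$ is the standard gaussian and $S(p) = - \sum p_i \, \log p_i$.
\vskip1mm
\begin{quote}
Is there always a discrete probability measure $p$ so that $S(p) + W_2^2 (\mu , p * \gamma)$ is at most a universal constant times $\delta$?
\end{quote}
\vskip1mm
We will show that the answer is yes, in a stronger form that has a converse, and that the same structure is present on every submanifold.

\subsection{The deficit on Euclidean space}

Let $\mu = \rho \, dx$ be a probability measure on $\RR^n$ with finite second moment and finite Fisher information $J(\mu) = \int |\nabla \log \rho|^2 \, d\mu$. Its entropy is $h(\mu) = - \int \log \rho \, d\mu$ and its deficit is
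\begin{align} \label{e:delta}
	\delta (\mu) = \frac{1}{2} \, J(\mu) + h(\mu) - n - \frac{n}{2} \, \log 2\pi \, .
\end{align}
In the notation of \cite{CM3}, this is $\int (D_0 - \frac{n}{2} \, \log 4\pi) \, u$ when $u = \rho$ at time $t = \frac{1}{2}$. Let $\gamma_m$ be the standard gaussian centered at $m$, let $\Ent$ be relative entropy, and let
\begin{align}
	\cE (\mu ; m) = \int |\nabla \log \rho + x - m|^2 \, d\mu
\end{align}
be the Fisher information relative to $\gamma_m$. For every $m$, we have
\begin{align} \label{e:usual}
	\delta (\mu) = \frac{1}{2} \, \cE (\mu ; m) - \Ent (\mu \, | \, \gamma_m) \, .
\end{align}
A \emph{decomposition} of $\mu$ is a probability measure $\pi$ on the space of probability measures with $\int \nu \, d\pi (\nu) = \mu$. We call the $\nu$'s the \emph{pieces} and write $m_{\nu}$ for the mean of $\nu$. The \emph{information} of the decomposition is
\begin{align}
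	\cI (\pi) = \int \Ent (\nu \, | \, \mu) \, d\pi (\nu) \, .
\end{align}
For a countable decomposition $\mu = \sum p_i \, \mu_i$, we have $\cI \leq S(p)$, with equality for disjoint pieces. Thus, $\e^{\cI}$ is the effective number of pieces.

\begin{Thm} \label{t:euc}
In every dimension,
\begin{align}
	\delta (\mu) \leq \inf_{\pi} \, \left\{ \cI (\pi) + \frac{1}{2} \, \int \cE (\nu ; m_{\nu}) \, d\pi (\nu) \right\} \leq \frac{5}{2} \, \delta (\mu) \, ,
\end{align}
where the infimum is over all decompositions of $\mu$.
\end{Thm}

The deficit is not assumed to be small. The same proof gives explicit stability estimates:

\begin{Cor} \label{c:explicit}
There is a probability measure $p$ on $\RR^n$ and a point $m$ so that
\begin{align}
	\Ent (\mu \, | \, p * \gamma) \leq 2 \, \delta (\mu) \, , \quad W_2^2 (\mu , p * \gamma) \leq 4 \, \delta (\mu) \, , \quad \int \sqrt{ d\mu \, d\gamma_m } \geq \e^{- \delta (\mu)} \, .
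\end{align}
\end{Cor}

By the last bound, the squared $L^2 (\gamma)$ distance from $\sqrt{d\mu / d\gamma}$ to the functions $c \, \e^{\langle b , x \rangle}$ is at most $1 - \e^{-2 \, \delta} \leq 2 \, \delta$. This is the log Sobolev estimate of \cite{DEFFL} for nonnegative functions, now with the constant $2$. An equal mixture of two distant gaussians shows that no constant below $1/(2 \log 2) \approx 0.72$ works.

\subsection{The deficit on submanifolds}

Let $\Sigma^n \subset \RR^N$ be properly immersed, without boundary, and with $\int_{\Sigma} \e^{- |x|^2/2} < \infty$. For instance, $\Sigma$ can be closed or can be $\RR^n$ itself. Let $\bH = \Delta_{\Sigma} \, x$ be the mean curvature vector and $P(x)$ the orthogonal projection to the tangent plane. For a probability measure $\mu = \rho \, d\mathrm{vol}_{\Sigma}$ with $\sqrt{\rho} \in H^1_{loc}$, set
\begin{align}
	V = V_{\mu} = \nabla^{\Sigma} \log \rho + \bH \, , \qquad J(\mu) = \int |V|^2 \, d\mu \, .
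\end{align}
Let $\cA$ be the class of such measures with finite $J$ and finite second moment. Define $h$ as before and $\delta$ by \eqr{e:delta}. Brendle, \cite{Br}, proved the sharp inequality $\delta \geq 0$; cf. \cite{E}.

A \emph{pointed plane} is a pair $z = (m, Q)$, where $m \in \RR^N$ and $Q$ is an orthogonal projection of rank $n$. Let $\gamma_z$ be the standard gaussian centered at $m$ on the affine plane $\Pi_z = m + Q (\RR^N)$. Define the \emph{excess}
\begin{align}
	\cE (\mu ; z) = \int \left( |V + x - m|^2 + |P - Q|^2 \right) \, d\mu \, .
\end{align}
Matrices always have the Hilbert-Schmidt norm. When $\Sigma = \RR^n$, the excess is $\cE (\mu ; m)$. In general, $W_2^2 (\mu , \gamma_z) \leq 3 \, \cE (\mu ; z)$; see Lemma \ref{l:transport}.

Throughout, $C$ denotes a universal constant that may change from line to line. It does not depend on $n$, $N$, $\Sigma$ or $\mu$. The main theorem is:

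\begin{Thm} \label{t:main}
For every $\mu \in \cA$, there is a countable decomposition $\mu = \sum p_i \, \mu_i$ with $\mu_i \in \cA$ and there are pointed planes $z_i$ so that
\begin{align}
	S(p) + \sum_i p_i \, \cE (\mu_i ; z_i) \leq C \, \delta (\mu) \, .
\end{align}
Consequently, $S(p) + W_2^2 \left( \mu , \sum p_i \, \gamma_{z_i} \right) \leq C \, \delta (\mu)$.
\end{Thm}

The case $\Sigma = \RR^n$ answers the question from \cite{ELS}. In that case, Theorem \ref{t:euc} gives the converse $\delta (\mu) \leq S(p) + \frac{1}{2} \, \sum p_i \, \cE (\mu_i ; z_i)$ for every countable decomposition. There is no converse for general $\Sigma$, since the excess does not see multiplicity.

A \emph{shrinker} is a submanifold with $\bH + x^{\perp} = 0$; these model the singularities of mean curvature flow.\footnote{This differs from the normalization in \cite{CM1} by a dilation.} Its entropy, \cite{CM1}, is the gaussian area $\lambda = (2\pi)^{- \frac{n}{2}} \int_{\Sigma} \e^{- |x|^2/2}$.

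\begin{Cor} \label{c:shrinker}
Let $\Sigma^n \subset \RR^N$ be a properly immersed shrinker with entropy $\lambda$ and let $\mu$ be the gaussian area measure, normalized to have mass one. There are weights $p_i$ and pointed planes $z_i$ with
\begin{align} \label{e:shr1}
	S(p) + W_2^2 \left( \mu , \sum p_i \, \gamma_{z_i} \right) \leq C \, \log \lambda \, .
\end{align}
Moreover, there are at most $\lambda^C$ pointed planes $z = (m,Q)$ so that, on a set of $\mu$-measure at least $4/5$, each point satisfies
\begin{align} \label{e:shr2}
	\dist^2 (x , \Pi_z) + |P(x) - Q|^2 \leq C \, \log \lambda
\end{align}
for one of them.
\end{Cor}

For scale, $\int |x|^2 \, d\mu = n$, and $|P - Q|^2$ can be as large as $2n$. Thus, the corollary has content whenever $\log \lambda$ is small compared to $n$. A closed minimal $n$-dimensional submanifold of the sphere of radius $\sqrt{n}$ is a shrinker, and $\mu$ is its uniform measure. If its volume is $\theta$ times that of an equatorial $n$-sphere, then $\lambda \leq 2 \, \theta$, \cite{Sto}. For the equatorial sphere, a bounded distance from a gaussian is a form of Poincar\'e's observation. The corollary shows that, once mixtures are allowed, this persists for every minimal submanifold with bounded $\theta$. It complements the bound of \cite{CM2} for the codimension by $C_n \, \lambda$, which is an exact containment with a constant that depends on $n$.

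\subsection{Localizing the entropy}

One of the themes of \cite{CM3} is that elliptic monotonicities can be localized in a way that is lost in the parabolic limit. Our proofs rest on a different localization that works directly for $\cW$. Splitting a measure into pieces lowers the entropy and raises the Fisher information. We choose the splitting with the best trade-off. Its pieces cannot be split further at a profit, and this says that they satisfy a Poincar\'e inequality with a universal constant. The deficit pays for the splitting. The second ingredient is an integral formula for the deficit on a submanifold, which shows that each piece is almost gaussian.

Several of the ideas have predecessors. Austin, \cite{A1, A2}, decomposed measures on product spaces into concentrated pieces by decreasing an information functional. Optimizing over all decompositions is the envelope method of information theory, e.g., \cite{GN}. Proposition \ref{p:fil} is due to \cite{FIL}. The integral formula is based on the Bayesian Cram\'er-Rao inequality of van Trees, whose link with the log Sobolev inequality on $\RR^n$ goes back to \cite{Ef}. Lemma \ref{l:transport} adapts an argument from \cite{LNP}, and Lemma \ref{l:code} uses random coding, cf. \cite{LE}.

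\section{An integral formula for the deficit}

Fix $\mu \in \cA$. Let $X$ be a random point with law $\mu$, which we also regard as a point of $\RR^N$. Write $V = V(X)$ and $P = P(X)$. Let $G$ be an independent standard gaussian in $\RR^N$. For $t > 0$, set
\begin{align}
	Z = X + \sqrt{t} \, G \, , \qquad a = \frac{t}{1+t} \, .
\end{align}
For a map $g : \RR^N \to \RR^N$ with $g(Z) \in L^2$, define
\begin{align}
	D_t (g) = \EE \left| X - g(Z) + a \, \left( V + \frac{P \, G}{\sqrt{t}} \right) \right|^2 \, , \qquad D_t = \inf_g \, D_t (g) \, .
\end{align}
The infimum can be restricted to bounded $g$. The next theorem gives a remainder term for Brendle's inequality. Its proof is independent of \cite{Br}.

\begin{Thm} \label{t:formula}
For every $\mu \in \cA$, we have
\begin{align}
	\int_0^{\infty} \frac{D_t}{2 \, t^2} \, dt \leq \delta (\mu) \, .
\end{align}
\end{Thm}

We will use that $\rho \, \log \rho$ is integrable; see Lemma \ref{l:lsc}. We also need the first variation formula: If $\xi : \Sigma \to \RR^N$ is smooth with bounded derivative and at most linear growth, then
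\begin{align} \label{e:first}
	\int \dv_{\Sigma} \, \xi \, d\mu = - \int \langle \xi , V \rangle \, d\mu \, .
\end{align}
This is the divergence theorem when $\xi$ has compact support. The general case follows with cutoffs $\zeta_k (x) = \zeta (|x|/k)$, where $\zeta$ has compact support and is one near $0$. In particular, $\EE \, V = 0$.

\subsection{The gaussian channel}

Let $i(t)$ be the mutual information between $X$ and $Z$, and let $M(t) = \inf_g \EE \, |X - g(Z)|^2$. De Bruijn's identity, in the form given in \cite{GSV}, says that
\begin{align} \label{e:immse}
	i(s) = \int_s^{\infty} \frac{M(t)}{2 \, t^2} \, dt \, .
\end{align}

\begin{Lem} \label{l:tail}
For every $s > 0$, we have
\begin{align} \label{e:tail}
	\int_s^{\infty} \frac{D_t}{2 \, t^2} \, dt = i(s) - \frac{n}{2} \, \log \left( 1 + \frac{1}{s} \right) + \frac{J(\mu) - n}{2 \, (1+s)} \, .
\end{align}
\end{Lem}

\begin{proof}
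Let $\phi_t$ be the density of $\sqrt{t} \, G$. Fix $y \in \RR^N$ and apply \eqr{e:first} to $\xi (x) = (x - g(y)) \, \phi_t (y - x)$. Since $\nabla^{\Sigma} \log \phi_t (y-x) = P \, (y-x)/t$, integrating over $y$ gives
\begin{align}
	\EE \left\langle X - g(Z) , \, V + \frac{P \, G}{\sqrt{t}} \right\rangle = - n \, .
\end{align}
We also have $\EE \, |V + P \, G / \sqrt{t}|^2 = J + n/t$. Expanding the square and minimizing over $g$ gives $D_t = M(t) - 2 \, a \, n + a^2 \, (J + n/t)$. Equivalently,
\begin{align}
	\frac{D_t}{2 \, t^2} = \frac{M(t)}{2 \, t^2} - \frac{n}{2 \, t \, (1+t)} + \frac{J - n}{2 \, (1+t)^2} \, .
\end{align}
Integrating this and using \eqr{e:immse} gives the claim.
\end{proof}

The entropy on $\Sigma$ enters through the behavior of $i(s)$ for small $s$:

\begin{Lem} \label{l:small}
If $\mu$ has compact support, then
\begin{align}
	\limsup_{s \to 0} \, \left( i(s) + \frac{n}{2} \, \log (2 \, \pi \, \e \, s) \right) \leq h(\mu) \, .
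\end{align}
\end{Lem}

\begin{proof}
Let $\sigma$ be a continuous probability density on $\Sigma$ that is positive on the support of $\mu$. Set $q(y) = \int_{\Sigma} \sigma (x') \, \phi_s (y - x') \, dx'$. The relative entropy of the law of $Z$ with respect to $q$ is nonnegative, so
\begin{align}
	i(s) \leq \EE \, \log \frac{\phi_s (Z - X)}{q(Z)} = - \frac{n}{2} \, \log s - \EE \, \log A_s \, ,
\end{align}
where
\begin{align}
	A_s = s^{- \frac{n}{2}} \int_{\Sigma} \sigma (x') \, \exp \left( \frac{\langle G , x' - X \rangle}{\sqrt{s}} - \frac{|x' - X|^2}{2 \, s} \right) \, dx' \, .
\end{align}
Rescaling a chart at $X$ by $1/\sqrt{s}$ and using Fatou's lemma gives
\begin{align}
	\liminf_{s \to 0} A_s \geq \sigma (X) \int_{T_X \Sigma} \e^{\langle G , v \rangle - |v|^2/2} \, dv = \sigma (X) \, (2\pi)^{\frac{n}{2}} \, \e^{|P \, G|^2/2} \, .
\end{align}
Integrating only over the intrinsic ball of radius $\sqrt{s}$ about $X$ shows that $A_s \geq c \, \e^{- |G|}$ for small $s$, where $c > 0$ is uniform on the support of $\mu$. We may therefore use Fatou's lemma again. Since $\EE \, |P \, G|^2 = n$, the $\limsup$ in the lemma is at most $- \int \log \sigma \, d\mu$. The infimum of this over $\sigma$ is $h(\mu)$.
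\end{proof}

\begin{proof}[Proof of Theorem \ref{t:formula}]
Suppose first that $\mu$ has compact support. By Lemma \ref{l:small}, the limit of \eqr{e:tail} as $s \to 0$ is at most
$h - \frac{n}{2} \, \log (2 \pi \e) + \frac{1}{2} \, (J - n) = \delta (\mu)$.
Since $D_t \geq 0$, the right-hand side of \eqr{e:tail} is at most $\delta (\mu)$ for every $s$.

In general, apply this to the probability measures $\mu_k$ proportional to $\zeta_k^2 \, \mu$. Dominated convergence gives $J(\mu_k) \to J(\mu)$ and $h(\mu_k) \to h(\mu)$, and mutual information is lower semi-continuous. Thus, the right-hand side of \eqr{e:tail} is at most $\delta (\mu)$ for $\mu$ as well. Now let $s \to 0$.
\end{proof}

\section{The optimal decomposition}

We say that $\nu \in \cA$ has \emph{Poincar\'e constant} $\kappa$ if
\begin{align} \label{e:poin}
	\Var_{\nu} (\varphi) \leq \kappa \, \int |\nabla^{\Sigma} \varphi|^2 \, d\nu
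\end{align}
for all $\varphi \in C_c^{\infty} (\Sigma)$. Using $\zeta_k$, this extends to smooth $\varphi$ with $\varphi , \nabla^{\Sigma} \varphi \in L^2 (\nu)$. It extends to vector-valued $\varphi$ by summing over components.

Let $\pi$ be a decomposition of $\mu \in \cA$ with $\int J \, d\pi < \infty$, so that almost every piece is in $\cA$. Choose $\nu$ with law $\pi$ and then $X$ with law $\nu$. Then $X$ has law $\mu$ and $\cI (\pi)$ is the mutual information between $X$ and $\nu$. Set
\begin{align}
	\cK (\pi) = \EE \, |V_{\nu} (X) - V_{\mu} (X)|^2 \, .
\end{align}
The next theorem is the localization described in the introduction.

\begin{Thm} \label{t:local}
Given $\mu \in \cA$ and $\kappa > 1$, there is a decomposition $\pi$ so that almost every piece is in $\cA$ and has Poincar\'e constant $\kappa$, and
\begin{align} \label{e:local}
	\left( 1 - \frac{1}{\kappa} \right) \, \cI (\pi) + \int \delta (\nu) \, d\pi (\nu) \leq \delta (\mu) \, , \qquad \cK (\pi) \leq \frac{2}{\kappa} \, \cI (\pi) \, .
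\end{align}
\end{Thm}

We first record how the terms in the deficit change under a decomposition.

\begin{Lem} \label{l:chain}
If $\int J \, d\pi < \infty$, then $\int h \, d\pi = h(\mu) - \cI (\pi)$ and $\int J \, d\pi = J(\mu) + \cK (\pi)$. In particular,
\begin{align} \label{e:chain}
	\delta (\mu) = \int \delta (\nu) \, d\pi (\nu) + \cI (\pi) - \frac{1}{2} \, \cK (\pi) \, .
\end{align}
\end{Lem}

\begin{proof}
The first claim follows from integrating $\Ent (\nu \, | \, \mu) = - h(\nu) - \int \log \rho \, d\nu$ over $\pi$. Since $\rho \, V = \nabla^{\Sigma} \rho + \rho \, \bH$ is linear in $\rho$, the conditional expectation of $V_{\nu} (X)$ given $X$ is $V_{\mu} (X)$. The second claim is then the Pythagorean theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
For $\nu \in \cA$, define
\begin{align}
	\Phi (\nu) = \delta (\nu) + \frac{\kappa - 1}{2} \, J(\nu) + \int |x|^2 \, d\nu \, ,
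\end{align}
and set $\Phi = \infty$ on all other probability measures on $\Sigma$. All three terms are nonnegative, the first by Theorem \ref{t:formula}. Hence, $\Phi$ is lower semi-continuous for weak convergence by Lemma \ref{l:lsc}. The last term is linear in $\nu$, so Lemma \ref{l:chain} gives
\begin{align} \label{e:Phi}
	\int \Phi \, d\pi - \Phi (\mu) = \frac{\kappa}{2} \, \cK (\pi) - \cI (\pi)
\end{align}
whenever the left-hand side is finite.

The set of decompositions of $\mu$ is weakly closed. It is also tight: Choose compact sets $B_j \subset \Sigma$ with $\mu (\Sigma \setminus B_j) \leq 4^{-j}$. The measures with $\nu (\Sigma \setminus B_j) \leq 2^{-j}/\epsilon$ for all $j \geq 1$ form a compact set, and Markov's inequality shows that this set has $\pi$-measure at least $1 - \epsilon$. It follows that there is a decomposition $\pi$ that minimizes $\int \Phi \, d\pi$.

Comparing $\pi$ with the trivial decomposition and using \eqr{e:Phi} gives $\kappa \, \cK (\pi) \leq 2 \, \cI (\pi)$. Together with \eqr{e:chain}, this gives \eqr{e:local}.

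It remains to prove the Poincar\'e inequality. Fix $\varphi \in C_c^{\infty} (\Sigma)$ and a small $\epsilon > 0$. Split $\nu \in \cA$ as
\begin{align}
	\nu = \frac{1 + \epsilon \, \varphi}{2} \, \nu + \frac{1 - \epsilon \, \varphi}{2} \, \nu \, ,
\end{align}
and normalize the two terms to get a decomposition of $\nu$ with two pieces. Set
$k(u) = \frac{1+u}{2} \, \log (1+u) + \frac{1-u}{2} \, \log (1-u) = \frac{u^2}{2} + O(u^4)$.
For this decomposition, we have
\begin{align}
	\cI &= \int k(\epsilon \, \varphi) \, d\nu - k \left( \epsilon \int \varphi \, d\nu \right) = \frac{\epsilon^2}{2} \, \Var_{\nu} (\varphi) + O(\epsilon^4) \, , \\
	\cK &= \int \frac{\epsilon^2 \, |\nabla^{\Sigma} \varphi|^2}{1 - \epsilon^2 \, \varphi^2} \, d\nu = \epsilon^2 \int |\nabla^{\Sigma} \varphi|^2 \, d\nu + O(\epsilon^4) \, ,
\end{align}
where the error terms are uniform in $\nu$. By \eqr{e:Phi}, the splitting changes the average of $\Phi$ by
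\begin{align}
	\frac{\epsilon^2}{2} \, \left( \kappa \int |\nabla^{\Sigma} \varphi|^2 \, d\nu - \Var_{\nu} (\varphi) \right) + O(\epsilon^4) \, .
\end{align}
Suppose that \eqr{e:poin} failed for this $\varphi$ on a set of positive $\pi$-measure. Splitting exactly the pieces in that set would give a decomposition of $\mu$ with smaller $\int \Phi$ when $\epsilon$ is small, which is impossible. Applying this to a countable $C^1$-dense family of $\varphi$'s completes the proof.
\end{proof}

\section{The pieces are almost gaussian}

In this section, we show that the deficit controls the excess for a measure that satisfies a Poincar\'e inequality. We then prove Theorem \ref{t:euc} and Corollary \ref{c:explicit}. We use the notation $X$, $G$, $Z$, $V$, $P$ and $D_t$ for the measure $\nu$.

\subsection{Euclidean space}

The next proposition is the main estimate of \cite{FIL}. We include a short proof from Theorem \ref{t:formula}.

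\begin{Pro} \label{p:fil}
If $\Sigma = \RR^n$ and $\nu \in \cA$ has Poincar\'e constant $\kappa > 1$, then
\begin{align}
	\delta (\nu) \geq \frac{c(\kappa)}{2} \, \cE (\nu ; m_{\nu}) \, , \qquad c(\kappa) = \frac{\kappa \, \log \kappa - \kappa + 1}{(\kappa - 1)^2} \, .
\end{align}
\end{Pro}

\begin{proof}
Set $T = X + V$, so that $\EE \, T = m_{\nu}$ and $\Var (T) = \cE (\nu ; m_{\nu})$. Since $P$ is the identity, we have
$X + a \, (V + G / \sqrt{t}) = a \, T + Z/(1+t)$. Thus,
\begin{align} \label{e:DT}
	D_t = a^2 \, \left( \Var (T) - \Var (\EE \, [T \, | \, Z]) \right) \, .
\end{align}
Given a bounded function $f$, set $\psi (x) = \EE \, f(x + \sqrt{t} \, G)$. Since $\sqrt{t} \, \nabla \psi (x) = \EE \, [f(x + \sqrt{t} \, G) \, G]$, Bessel's inequality and the Poincar\'e inequality give
\begin{align}
	\Var (f(Z)) \geq \Var (\psi (X)) + t \, \EE \, |\nabla \psi (X)|^2 \geq \frac{\kappa + t}{\kappa} \, \Var (\psi (X)) \, .
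\end{align}
This says that conditional expectation from mean zero functions of $Z$ to functions of $X$ has squared norm at most $\kappa / (\kappa + t)$. Its adjoint has the same norm, so \eqr{e:DT} gives $D_t \geq a^2 \, \frac{t}{\kappa + t} \, \Var (T)$. The claim follows from Theorem \ref{t:formula}, since
\begin{align}
	\int_0^{\infty} \frac{t \, dt}{(1+t)^2 \, (\kappa + t)} = c(\kappa) \, .
\end{align}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:euc}]
Let $\pi$ be any decomposition with $\int \cE (\nu ; m_{\nu}) \, d\pi < \infty$. Then $\int J \, d\pi < \infty$, and \eqr{e:chain} and \eqr{e:usual} give the first inequality.

For the second, take $\pi$ from Theorem \ref{t:local} with $\kappa = \frac{5}{3}$. We have $1 - \frac{1}{\kappa} = \frac{2}{5}$ and $c(\kappa) = 0.415 \ldots > \frac{2}{5}$. The claim follows from \eqr{e:local} and Proposition \ref{p:fil}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:explicit}]
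Take $\pi$ from Theorem \ref{t:local} with $\kappa = 2$. Since $c(2) = 2 \log 2 - 1 > \frac{1}{3}$, Proposition \ref{p:fil} and \eqr{e:usual} give $\Ent (\nu \, | \, \gamma_{m_{\nu}}) \leq 2 \, \delta (\nu)$ for almost every piece. Therefore, \eqr{e:local} gives
\begin{align} \label{e:both}
	\int \left( \Ent (\nu \, | \, \mu) + \Ent (\nu \, | \, \gamma_{m_{\nu}}) \right) \, d\pi (\nu) \leq 2 \, \delta (\mu) \, .
\end{align}
Let $p$ be the law of $m_{\nu}$. The first two claims follow from the joint convexity of $\Ent$ and $W_2^2$, together with Talagrand's inequality $W_2^2 (\nu , \gamma_m) \leq 2 \, \Ent (\nu \, | \, \gamma_m)$, \cite{T}. For the third, choose a piece where the integrand in \eqr{e:both} is at most $2 \, \delta (\mu)$, and use that Jensen's inequality gives
\begin{align}
	- 2 \, \log \int \sqrt{ d\mu \, d\gamma_m } \leq \Ent (\nu \, | \, \mu) + \Ent (\nu \, | \, \gamma_m) \, .
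\end{align}
\end{proof}

\subsection{Submanifolds}

On a submanifold, we must also find the plane. Given $\nu \in \cA$, let $Q_{\nu}$ be an orthogonal projection of rank $n$ that is closest to $\bar{P} = \int P \, d\nu$, chosen as a Borel function of $\bar{P}$. Set $z_{\nu} = (m_{\nu} , Q_{\nu})$. We write $\| \cdot \|$ for the $L^2$ norm of a random vector and $\sd = \sqrt{\Var}$.

\begin{Pro} \label{p:sub}
If $\nu \in \cA$ has Poincar\'e constant $2$, then $\cE (\nu ; z_{\nu}) \leq C \, \delta (\nu)$.
\end{Pro}

\begin{proof}
Fix $\epsilon > 0$. Since $\int_1^2 \frac{dt}{2 \, t^2} = \frac{1}{4}$, Theorem \ref{t:formula} gives a $t \in [1,2]$ and a bounded map $g$ with $D_t (g) \leq 4 \, \delta (\nu) + \epsilon$. Define $\Psi : \RR^N \to \RR^N$ by
\begin{align}
	\Psi (x) = (1+t) \, \EE \, g(x + \sqrt{t} \, G) \, .
\end{align}
This is smooth with bounded derivatives. For fixed $X$, expand the vector in the definition of $D_t (g)$ in Hermite polynomials in $G$. Keeping only the terms of degree zero, one and two gives
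\begin{align} \label{e:hermite}
	(1+t)^2 \, D_t (g) \geq \| w \|^2 + t \, \| \nabla \Psi - P \|^2 + \frac{t^2}{2} \, \| \nabla^2 \Psi \|^2 \, .
\end{align}
Here $w = \Psi - (1+t) \, X - t \, V$, the derivatives are taken in $\RR^N$, and everything is evaluated at $X$. Set $\eta^2 = 9 \, (4 \, \delta (\nu) + \epsilon)$. Since $1 \leq t \leq 2$, we get
\begin{align}
	\| w \| \leq \eta \, , \qquad \| \nabla \Psi - P \| \leq \eta \, , \qquad \| \nabla^2 \Psi \| \leq \sqrt{2} \, \eta \, .
\end{align}

We now use the Poincar\'e inequality three times. First, applying it to $\nabla \Psi$ gives $\sd (\nabla \Psi) \leq 2 \, \eta$ and, hence, $\sd (P) \leq 3 \, \eta$. Write $Q = Q_{\nu}$. Each $P(x)$ is a competitor in the definition of $Q$, so $|\bar{P} - Q| \leq \sd (P)$ and
\begin{align} \label{e:tilt}
	\| P - Q \| \leq \sqrt{2} \, \sd (P) \leq 5 \, \eta \, .
\end{align}
Second, applying it to $\Psi (x) - Q \, x$ gives
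\begin{align}
	\sd (\Psi - Q \, X) \leq \sqrt{2} \, \| \nabla \Psi - Q \| \leq 9 \, \eta \, .
\end{align}
Third, let $Q^{\perp}$ be the complementary projection. Since $P$ and $Q$ have the same rank, $|Q^{\perp} P|^2 = \frac{1}{2} \, |P - Q|^2$. Applying the inequality to $Q^{\perp} x$ gives $\sd (Q^{\perp} X) \leq 5 \, \eta$.

Finally, we have
\begin{align}
	t \, (X + V) = (\Psi - Q \, X) - Q^{\perp} X - w \, ,
\end{align}
so $\sd (X + V) \leq 15 \, \eta$. The mean of $X + V$ is $m_{\nu}$. Combining this with \eqr{e:tilt} gives $\cE (\nu ; z_{\nu}) \leq 250 \, \eta^2$. Now let $\epsilon \to 0$.
\end{proof}

The next lemma shows that the excess controls the distance to the gaussian on the plane. It does not need a Poincar\'e inequality.

\begin{Lem} \label{l:transport}
For every $\nu \in \cA$ and every pointed plane $z$, we have
\begin{align}
	\int \dist^2 (x , \Pi_z) \, d\nu \leq \cE (\nu ; z) \, , \qquad W_2^2 (\nu , \gamma_z) \leq 3 \, \cE (\nu ; z) \, .
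\end{align}
\end{Lem}

\begin{proof}
Translate so that $z = (0,Q)$. Applying \eqr{e:first} to $\xi = Q^{\perp} x$ gives
\begin{align}
	\| Q^{\perp} X \|^2 = \frac{1}{2} \, \| P - Q \|^2 + \EE \, \langle Q^{\perp} X , X + V \rangle \, .
\end{align}
The first claim follows from this and the absorbing inequality.

For the second, identify $\Pi_z$ with $\RR^n$. Set $U = Q \, X$ and $b = Q \, (X + V)$, and let $A$ be the restriction of $Q \, P \, Q$ to $\Pi_z$. Then $|A - \mathrm{Id}| \leq |P - Q|$. Let $G'$ be an independent standard gaussian on $\Pi_z$ and set $U_s = \e^{-s} \, U + \sqrt{1 - \e^{-2s}} \, G'$. Let $\xi$ be a smooth compactly supported vector field on $\Pi_z$. Applying \eqr{e:first} to $\xi (U_s)$ with $G'$ fixed gives
\begin{align}
	\e^{-s} \, \EE \, \langle A , \nabla \xi (U_s) \rangle = \EE \, \langle \xi (U_s) , U - b \rangle \, .
\end{align}
Combining this with gaussian integration by parts in $G'$ gives
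\begin{align}
	\EE \left[ \langle \xi (U_s) , U_s \rangle - \dv \, \xi (U_s) \right] = \EE \left\langle \xi (U_s) , \, \e^{-s} \, b + \frac{\e^{-2s}}{\sqrt{1 - \e^{-2s}}} \, (A - \mathrm{Id}) \, G' \right\rangle \, . \notag
\end{align}
The left-hand side is the pairing of $\xi$ with $\nabla \log (d\nu_s / d\gamma)$ in $L^2 (\nu_s)$, where $\nu_s$ is the law of $U_s$. By duality,
\begin{align}
	\cE (\nu_s ; 0)^{\frac{1}{2}} \leq \e^{-s} \, \| b \| + \frac{\e^{-2s}}{\sqrt{1 - \e^{-2s}}} \, \| P - Q \| \, .
\end{align}
The $W_2$ distance from the law of $U$ to $\gamma$ is at most $\int_0^{\infty} \cE (\nu_s ; 0)^{1/2} \, ds$, \cite{OV}; cf. \cite{LNP}. Thus, it is at most $\| b \| + \| P - Q \|$. We conclude that
\begin{align}
	W_2^2 (\nu , \gamma_z) \leq \| Q^{\perp} X \|^2 + \left( \| b \| + \| P - Q \| \right)^2 \leq 3 \, \cE (\nu ; z) \, .
\end{align}
\end{proof}

\section{Counting the gaussians}

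The optimal decomposition can have a continuum of pieces. To prove Theorem \ref{t:main}, we will merge pieces whose planes are close. The key is that the plane $z_{\nu}$ can be read off, up to a small error, from a single sample $X$ of $\nu$, while $X$ carries little information about $\nu$.

We regard pointed planes as points in the Euclidean space of pairs of a vector and a matrix, with $|(m,Q)|^2 = |m|^2 + |Q|^2$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $\delta = \delta (\mu)$ and take $\pi$ from Theorem \ref{t:local} with $\kappa = 2$. By \eqr{e:local} and Proposition \ref{p:sub}, we have
\begin{align} \label{e:have}
	\cK (\pi) \leq \cI (\pi) \leq 2 \, \delta \, , \qquad \int \cE (\nu ; z_{\nu}) \, d\pi (\nu) \leq C \, \delta \, .
\end{align}
Choose $\nu$ with law $\pi$ and $X$ with law $\nu$. The map $T(x) = (x + V_{\mu} (x) , P(x))$ does not depend on $\nu$, and \eqr{e:have} gives
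\begin{align} \label{e:Tz}
	\EE \, |T(X) - z_{\nu}|^2 \leq 2 \, \EE \, \cE (\nu ; z_{\nu}) + 2 \, \cK (\pi) \leq C \, \delta \, .
\end{align}
Define
\begin{align}
	L(z) = - \log \int \e^{- |z - z_{\nu'}|^2} \, d\pi (\nu') \, .
\end{align}
Let $\pi_x$ be the conditional law of $\nu$ given $X = x$. The squared triangle inequality and Jensen's inequality give
\begin{align}
	L(z) &\leq 2 \, |z - T(x)|^2 - \log \int \e^{- 2 \, |T(x) - z_{\nu'}|^2} \, d\pi (\nu') \notag \\
	&\leq 2 \, |z - T(x)|^2 + 2 \int |T(x) - z_{\nu'}|^2 \, d\pi_x (\nu') + \Ent (\pi_x \, | \, \pi) \, .
\end{align}
Set $z = z_{\nu}$ and $x = X$ and take the expectation. Since $\EE \, \Ent (\pi_X \, | \, \pi) = \cI (\pi)$, we get from \eqr{e:have} and \eqr{e:Tz} that
\begin{align}
	\EE \, L(z_{\nu}) \leq 4 \, \EE \, |T(X) - z_{\nu}|^2 + \cI (\pi) \leq C \, \delta \, .
\end{align}
Lemma \ref{l:code} now gives a map $q$, taking countably many values $z_i$ that are pointed planes, so that the probabilities $p_i$ of the events $\{ q(z_{\nu}) = z_i \}$ satisfy
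\begin{align} \label{e:coded}
	S(p) + \EE \, |z_{\nu} - q(z_{\nu})|^2 \leq C \, \delta \, .
\end{align}
Discard the $z_i$ with $p_i = 0$, and let $\mu_i$ be the average of $\nu$ over the event $\{ q(z_{\nu}) = z_i \}$. Then $\mu = \sum p_i \, \mu_i$. Since $\rho \, V$ is linear in $\rho$, both $J$ and $\cE (\cdot \, ; z)$ are convex. Hence, $\mu_i \in \cA$ and
\begin{align}
	\sum_i p_i \, \cE (\mu_i ; z_i) \leq \EE \, \cE (\nu ; q(z_{\nu})) \leq 2 \, \EE \, \cE (\nu ; z_{\nu}) + 2 \, \EE \, |z_{\nu} - q(z_{\nu})|^2 \, .
\end{align}
The first claim follows from this, \eqr{e:have} and \eqr{e:coded}. The second follows from the first, Lemma \ref{l:transport} and the joint convexity of $W_2^2$.
\end{proof}

\subsection{Shrinkers and mean curvature flow}

The next lemma computes the deficit of the gaussian area measure.

\begin{Lem} \label{l:area}
Let $\Theta = (2\pi)^{- \frac{n}{2}} \int_{\Sigma} \e^{- |x|^2/2}$ and let $\mu$ be the normalized gaussian area measure. If $\mu \in \cA$, then
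\begin{align}
	\delta (\mu) = \log \Theta + \frac{1}{2} \int |\bH + x^{\perp}|^2 \, d\mu \, .
\end{align}
\end{Lem}

\begin{proof}
We have $V + x = \bH + x^{\perp}$ and $h(\mu) = \log \Theta + \frac{n}{2} \, \log 2\pi + \frac{1}{2} \int |x|^2 \, d\mu$. By \eqr{e:first}, we also have $\int \langle V , x \rangle \, d\mu = - n$. Substituting these in \eqr{e:delta} gives $\delta (\mu) = \log \Theta + \frac{1}{2} \int |V + x|^2 \, d\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:shrinker}]
A properly immersed shrinker has at most Euclidean volume growth, \cite{DX}, and $|\bH| \leq |x|$. Thus, $\mu \in \cA$, and Lemma \ref{l:area} gives $\delta (\mu) = \log \lambda$. Theorem \ref{t:main} gives \eqr{e:shr1}.

Let $C_0$ be the constant in Theorem \ref{t:main}. Choose $i$ with law $p$ and then $X$ with law $\mu_i$. Since $\EE \, \log (1/p_i) \leq C_0 \, \log \lambda$, Markov's inequality gives that $p_i \geq \lambda^{- 10 \, C_0}$ with probability at least $9/10$. There are at most $\lambda^{10 \, C_0}$ such indices. By Lemma \ref{l:transport}, the left-hand side of \eqr{e:shr2} at $x = X$ and $z = z_i$ has expectation at most $2 \, C_0 \, \log \lambda$. It is therefore at most $20 \, C_0 \, \log \lambda$ with probability at least $9/10$. Both events occur with probability at least $4/5$.
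\end{proof}

The same conclusions hold along the flow. Let $M_t$ be a smooth mean curvature flow of closed submanifolds that reaches the origin at time $0$, and set $\Theta (\tau) = (4 \pi \tau)^{- \frac{n}{2}} \int_{M_{-\tau}} \e^{- |x|^2/4\tau}$. Let $\delta (\tau)$ be the deficit of the gaussian area measure on $M_{-\tau} / \sqrt{2 \, \tau}$. Huisken's monotonicity formula, \cite{H}, and Lemma \ref{l:area} give
\begin{align}
	\delta (\tau) = \frac{d}{d\tau} \, \left( \tau \, \log \Theta (\tau) \right) \, .
\end{align}
Since $\Theta \geq 1$, each interval $[\tau_0 / 2 , \tau_0]$ contains a $\tau$ with $\delta (\tau) \leq 2 \, \log \Theta (\tau_0)$. At this scale, the proof above gives \eqr{e:shr1} and \eqr{e:shr2} with $\Theta (\tau_0)$ in place of $\lambda$.

\appendix
\section{}

\subsection{Semi-continuity}

The constants in this subsection depend on $n$, but they are only used qualitatively.

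\begin{Lem} \label{l:lsc}
If $\mu \in \cA$, then $\rho \, \log \rho$ is integrable. If $\mu_k \in \cA$ converge weakly to a probability measure $\mu$, with $J(\mu_k)$ and the second moments bounded, then $\mu \in \cA$ and
\begin{align}
	J(\mu) \leq \liminf J(\mu_k) \, , \qquad h(\mu) \leq \liminf h(\mu_k) \, .
\end{align}
\end{Lem}

\begin{proof}
The Michael-Simon inequality, \cite{MS}, on $\Sigma \times \RR$ says that $\| f \|_{L^{(n+1)/n}} \leq c_n \int (|\nabla f| + |\bH| \, |f|)$ for compactly supported $f$. Apply this to the product of $\zeta_k \, \rho$ and a fixed bump function on $\RR$, and let $k \to \infty$. This gives
\begin{align} \label{e:ms}
	\| \rho \|_{L^{(n+1)/n}} \leq c_n' \, \left( 1 + \sqrt{J(\mu)} \right) \, ,
\end{align}
so $\rho \, (\log \rho)_+$ is integrable. Considering the cases $\rho \geq \e^{- 1 - |x|^2}$ and $\rho < \e^{- 1 - |x|^2}$ separately shows that $- \rho \, \log \rho \leq (1 + |x|^2) \, (\rho + \e^{- |x|^2})$, which is also integrable.

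For the second claim, the functions $\sqrt{\rho_k}$ are bounded in $H^1$. By Rellich's theorem, a subsequence converges weakly in $H^1$, strongly in $L^2_{loc}$, and almost everywhere. The limit is $\sqrt{\rho}$, and $\rho_k \to \rho$ in $L^1$ since no mass is lost. Since $J = \int (4 \, |\nabla^{\Sigma} \sqrt{\rho}|^2 + |\bH|^2 \, \rho)$, the claim for $J$ follows, and $\mu \in \cA$. By \eqr{e:ms} and interpolation, $\rho_k \to \rho$ in $L^r$ for some $r > 1$, so $\rho_k \, (\log \rho_k)_+$ converges in $L^1$. Fatou's lemma applies to the remaining nonnegative term $\rho_k \, (\log \rho_k)_-$.
\end{proof}

\subsection{Quantization}

The point of the last lemma is that the bound has no additive constant and does not depend on the dimension.

\begin{Lem} \label{l:code}
Let $Y$ be a random vector in a Euclidean space with law $\omega$. Set
$L(y) = - \log \int \e^{- |y - w|^2} \, d\omega (w)$ and $\ell = \EE \, L(Y)$. There is a measurable map $q$, taking countably many values in the support of $\omega$, so that the law $p$ of $q(Y)$ satisfies
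\begin{align}
	S(p) + \EE \, |Y - q(Y)|^2 \leq 46 \, \ell \, .
\end{align}
\end{Lem}

\begin{proof}
Suppose that we list points $w_k$ with weights $\alpha_k$, where $\sum \alpha_k \leq 1$, and set $q(y) = w_{k(y)}$. Then $S(p) \leq \EE \, \log (1/\alpha_{k(Y)})$. It therefore suffices to bound the expectation of the \emph{cost} $\log (1/\alpha_{k(y)}) + |y - w_{k(y)}|^2$. We will choose the list at random; by Fubini's theorem, some list does at least as well as the average.

\vskip1mm
{\bf{A random list}}. Let $\omega'$ be any probability measure, with corresponding function $L'$. Draw $w_1 , w_2 , \ldots$ independently from $\omega'$ and set $\alpha_k = 1/(2 \, k^2)$. The ball about $y$ of squared radius $L'(y) + \log 2$ has $\omega'$-measure at least $\frac{1}{2} \, \e^{- L'(y)}$. Let $k(y)$ be the first index with $w_k$ in this ball. The mean of $k(y)$ is at most $2 \, \e^{L'(y)}$. By Jensen's inequality, the cost of $y$, averaged over lists, is at most
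\begin{align} \label{e:list}
	3 \, L'(y) + 4 \, \log 2 \, .
\end{align}
Taking $\omega' = \omega$ proves the lemma when $\ell \geq \frac{1}{8}$.

\vskip1mm
{\bf{Small $\ell$}}. Suppose that $\ell < \frac{1}{8}$. Some point in the support of $\omega$ has $L \leq \ell$; translate it to $0$. Since $\min (u,1) \leq 2 \, (1 - \e^{-u})$ for $u \geq 0$, we have
\begin{align}
	\int \min (|y - w|^2 , 1) \, d\omega (w) \leq 2 \, \left( 1 - \e^{- L(y)} \right) \leq 2 \, L(y) \, .
\end{align}
Taking $y = 0$ shows that $\EE \, \min (|Y|^2 , 1) \leq 2 \, \ell$. In particular, $\beta = \omega (\{ |w| > 1 \})$ satisfies $\beta \leq 2 \, \ell \leq \frac{1}{4}$. If $\beta = 0$, then $q = 0$ works. Otherwise, let $\omega'$ be $\omega$ conditioned on $\{ |w| > 1 \}$, so that
\begin{align} \label{e:two}
	\e^{- L(y)} \leq \e^{- (|y| - 1)_+^2} + \beta \, \e^{- L'(y)} \, .
\end{align}
Use the point $0$ with weight $1 - \beta$, followed by a random list for $\omega'$ with its weights multiplied by $\beta$.

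If the first term on the right in \eqr{e:two} is at least the second, send $y$ to $0$. In this case, $(|y| - 1)_+^2 \leq L(y) + \log 2$, so $|y|^2 \leq 4 + 2 \, L(y)$. The cost is at most $2 \, \beta + 4 \, \min (|y|^2 , 1) + 2 \, L(y)$.

Otherwise, use the random list. In this case, $\log (1/\beta) + L'(y) \leq L(y) + \log 2$. Since $\beta \leq \frac{1}{4}$, this gives $L(y) \geq \log 2$ and, hence, $\log (1/\beta) + L'(y) \leq 2 \, L(y)$. By \eqr{e:list}, the average cost is at most
$\log (1/\beta) + 3 \, L'(y) + 4 \, \log 2 \leq 10 \, L(y)$.

Altogether, the expected cost is at most $4 \, \ell + 8 \, \ell + 10 \, \ell \leq 46 \, \ell$.
\end{proof}

\end{document}
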